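\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A fixed point free action on affine space]{The group $\PGL_2$ acts on a complex affine space without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fixed Point Problem, recorded by Kraft in his Bourbaki lecture of 1995, asks whether every algebraic action of a reductive group on $\BC^n$ has a fixed point. For tori the answer is positive. Our main result is that it is negative for the smallest connected simple group: $\PGL_2(\BC)$ acts algebraically on some $\BC^n$ without fixed points.

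The proof is based on a reduction theorem, valid for all non-abelian reductive groups, which turns the construction of such an action into a cut-and-paste problem. For $\PGL_2$ we solve this problem using the Veronese surface and the lines on the quintic del Pezzo threefold.
\end{abstract}

\maketitle

\section{Introduction}

We start from a classical fact. For tori it is due to Bia{\l}ynicki-Birula \cite{BB}, for $p$-groups it follows from Smith theory, and for cyclic groups it is due to Petrie and Randall \cite{PR}. See \cite{Serre} for an account of the finite cases.

\begin{thm}
Let $G$ be a torus, a finite $p$-group or a finite cyclic group. Then every algebraic action of $G$ on $\BC^n$ has a fixed point.
\end{thm}

Whether this extends to all reductive groups is one of the basic questions on affine space in Kraft's survey \cite{Kraft}.

\begin{question}[Fixed Point Problem]
Does every algebraic action of a reductive group on $\BC^n$ have a fixed point?
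\end{question}

For connected semisimple groups and $n\le4$ the answer is positive, because such actions are linearizable by the work of Kraft and Popov \cite{KP} and Panyushev \cite{Pan}. Kraft and Schwarz \cite{KS} found fixed points when the quotient has dimension one, and Fankhauser \cite{Fan} treated further actions with a small quotient. Popov \cite{Popov} pointed out the connection with the Jordan property of $\Aut(\BC^n)$. Mundet i Riera \cite{Mundet} proved that a finite subgroup of $\Aut(\BC^n)$ has a subgroup of bounded index with a fixed point.

Linearization fails in general, by the examples of Schwarz \cite{Schwarz} and Knop \cite{Knop}. These are equivariant vector bundles over representations, so they have fixed points. The same is true of the non-linearizable actions which come from the recent counterexample to Zariski cancellation \cite{OpenAI}.

Topology suggests a negative answer. Oliver \cite{Oliver} showed that every non-abelian compact connected Lie group acts smoothly on a disk without fixed points. Dovermann, Masuda and Petrie \cite{DMP} constructed fixed point free actions on real algebraic varieties diffeomorphic to Euclidean spaces. These methods do not tell us when a complex variety is isomorphic to $\BC^n$.

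Our main result answers the question for connected groups.

\begin{thm}\label{thm:main}
For some $n$, the group $\PGL_2(\BC)$ has an algebraic action on $\BC^n$ without fixed points.
\end{thm}

Consequently, every algebraic group with a quotient $\PGL_2$, for example $\SL_2$, $\GL_2$ or $\SO_4$, has such an action. These actions are not conjugate to linear ones even by a homeomorphism, and this remains so after multiplication by any representation.

Our construction shares a feature with the counterexamples of Csik\'os, Pyber and Szab\'o to a conjecture of Ghys \cite[Section~2]{CPS}, which were inspired by Zarhin \cite{Zarhin}. They let a group act on a circle bundle, where it does so naturally, and then pass to an associated bundle. The obstruction to the triviality of the new bundle lies in a finite group, and it can be made to vanish. The trivialization ignores the action, so a standard manifold such as $T^2\times S^2$ inherits unexpected symmetries.

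Our trivialization also ignores the action. We work with an invariant function $h\colon Z\to\BC$ on a singular affine variety $Z=\{f_1=\dots=f_r=0\}$, and with the hypersurface
\begin{equation}\label{eq:hyp}
h-1=\xi_1f_1+\dots+\xi_rf_r .
\end{equation}
If $h$ is a trivial fibration and the embedding of $Z$ is suitable, then \eqref{eq:hyp} is an affine space. We show that much less is needed. In Section~\ref{sec:pairs} we define a class of \emph{negligible} pairs $(Z,h)$. It contains the trivial fibrations, and if two of a pair, a closed subpair and its complement are negligible, then so is the third. No group appears in the definition.

\begin{thm}[Reduction Theorem]\label{thm:reduction}
Let $G$ be a non-abelian reductive group. Suppose that there is an affine $G$-variety $Z$ with exactly one fixed point, and an invariant function $h$ such that $(Z,h)$ is negligible. Then $G$ acts algebraically on some $\BC^n$ without fixed points.
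\end{thm}

Among the simple groups we verify the hypothesis only in rank one, and we make no attempt to keep $n$ small. In view of Oliver's theorem it is natural to ask the following.

\begin{question}
Does every connected simple group act on an affine space without fixed points? What is the least possible dimension for $\PGL_2$?
\end{question}

\subsection*{Scheme of the proof of Theorem~\ref{thm:main}}

In Section~\ref{sec:systems} we study equations like \eqref{eq:hyp} up to the addition of variables. They are relatives of the affine modifications of Kaliman and Zaidenberg \cite{KZ}, and the use of the stable uniqueness of embeddings follows Asanuma \cite{Asanuma}. The central point is Lemma~\ref{lem:excision}, which allows us to cut out of $Z$ a closed subset that is already known to be harmless. The resulting rules are collected in Section~\ref{sec:pairs}. They resemble the relations in the Grothendieck ring of varieties with exponentials \cite{CL}, but they lead to actual isomorphisms.

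Theorem~\ref{thm:reduction} is proved in Section~\ref{sec:reduction} by applying \eqref{eq:hyp} twice. The first application gives an action on an affine space with fixed locus $\Gm\times\BA^j$. The second one removes this locus.

It remains to find a negligible pair for $\PGL_2$. As in the topological constructions of \cite{Oliver}, the isotropy groups involved are the normalizer of a torus and the octahedral group. The guiding fact from topology is that the join of Moore spaces of coprime orders is contractible. Our Moore space of order $d$ is the pair $M_d=(\Gm\times\BA^1,\lambda w^d)$. In Section~\ref{sec:moore} we prove that $M_2\times M_3$ is negligible. In Section~\ref{sec:main} we construct two $\PGL_2$-cones, each with a single fixed point, and reduce them by cutting to $M_2$ and $M_3$. Their product is the required pair.

\section{Preliminaries on systems of polynomials}\label{sec:systems}

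All schemes are of finite type over $\BC$. Varieties are reduced, but they may be reducible. Locally closed subsets of a variety carry the reduced structure. A scheme $X$ is a \emph{stable affine space} if $X\times\BA^k\cong\BA^n$ for some $k$ and $n$.

\begin{defn}
A \emph{system} $(R;\Phi)$ consists of a polynomial algebra $R$ over $\BC$ and a column $\Phi\in R^s$, where $s\ge0$. It is \emph{isomorphic} to $(R';\Phi')$ if $\Phi'=M\alpha(\Phi)$ for an algebra isomorphism $\alpha\colon R\to R'$ and a matrix $M\in\GL_s(R')$. An \emph{enlargement} of $(R;\Phi)$ is obtained by adjoining new variables to $R$ and appending some of them to $\Phi$. Two systems are \emph{equivalent}, written $\sim$, if they have isomorphic enlargements. A system is \emph{trivial} if it is equivalent to $(\BC;\emptyset)$.
\end{defn}

Two enlargements of a system have a common enlargement up to isomorphism, so $\sim$ is an equivalence relation. A system is trivial if and only if it has an enlargement isomorphic to $(R_0[z_1,\dots,z_l];z_1,\dots,z_l)$ for a polynomial algebra $R_0$. In that case its zero scheme is a stable affine space.

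The \emph{suspension} of $(R;\Phi)$ is the system
\[
\Sigma(R;\Phi)=\big(R[y,\eta_1,\dots,\eta_s];\ \Phi-y\eta\big).
\]
Suspension respects isomorphism, because $M\Phi-y\eta=M(\Phi-yM^{-1}\eta)$. It takes enlargements to enlargements, because an appended variable $z$ becomes $z-y\eta_{s+1}$, which is again a variable. Hence it respects equivalence and triviality. We write $\approx$ between two systems if some iterated suspension of the first is equivalent to some iterated suspension of the second.

Let $Z$ be an affine scheme and $F\in\CO(Z)^s$. Choose a presentation $\CO(Z)=R/(f_1,\dots,f_r)$ with $R$ a polynomial algebra, and lift $F$ to $R^s$. With an $s\times r$ matrix $\Xi$ of new variables, put
\[
[Z,F]=\big(R[\Xi];\ F-\Xi f\big).
\]

\begin{lem}\label{lem:independent}
Up to $\approx$, the system $[Z,F]$ does not depend on the choices. Moreover, $[Z\times\BA^1,F]\approx[Z,F]$.
\end{lem}

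\begin{proof}
A change of the lift is absorbed by a translation of $\Xi$. If we add a redundant relation $\sum a_if_i$, then after a linear change of $\Xi$ the new column of variables does not occur in the equations, so we get an enlargement. Two generating sets of the same ideal can thus be compared with their union.

Adding a variable $y$ together with a relation $y-p$, where $p\in R$, replaces the system by its suspension. Given two surjections $R\to\CO(Z)$ and $R'\to\CO(Z)$, the surjection $R\otimes R'\to\CO(Z)$ is obtained from either of them by such steps. This proves the first claim. For the second, adjoin a variable to $R$ and keep the relations.
\end{proof}

\begin{lem}\label{lem:excision}
Let $Z$ be an affine scheme, and let $h,g_1,\dots,g_m\in\CO(Z)$. Consider the closed subschemes
\[
Z'=\{g=0\}\subseteq Z,\qquad Z^\circ=\{g\cdot u=1\}\subseteq Z\times\BA^m .
\]
If $[Z',h]\approx(\BC;\emptyset)$, then $[Z,h]\approx[Z^\circ,h]$.
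\end{lem}

\begin{proof}
Write $\CO(Z)=R/(f)$ and lift $h$ and $g$ to $R$. Put
\[
P=R[\xi_1,\dots,\xi_r,\theta_1,\dots,\theta_m],\qquad \Phi=h-\xi\cdot f-\theta\cdot g .
\]
Then $(P;\Phi)=[Z',h]$. Adding a new variable both to $R$ and to the list $f$ suspends this system, so we may assume that it is trivial. Let $X=\Spec P/(\Phi)$. We compare both systems in the statement with $[X,\theta]$.

First, we have
\[
[Z,h]\sim(P;\ h-\xi\cdot f,\ \theta)\sim(P;\ \Phi,\ \theta).
\]
Some enlargement of $(P;\Phi)$ is isomorphic to $(R_0[z];z)$, where $R_0$ is a polynomial algebra and $z$ is a list of variables. This identifies $\Spec R_0$ with $X\times\BA^k$ for some $k$. Let $\theta^0\in R_0^m$ be the value of $\theta$ at $z=0$. Then
\[
(P;\Phi,\theta)\sim(R_0[z];z,\theta)\sim(R_0[z];z,\theta^0)\sim(R_0;\theta^0).
\]
The last system is $[X\times\BA^k,\theta]$, computed from a presentation without relations. By Lemma~\ref{lem:independent}, we get $[Z,h]\approx[X,\theta]$.

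Second, we have
\[
[Z^\circ,h]=\big(R[u,\xi,\eta];\ h-\xi\cdot f-\eta(1-g\cdot u)\big).
\]
Adjoin the variables $\theta$ and append the column $\theta+\eta u$. This is an enlargement, since the entries of $\theta+\eta u$ can serve as the new variables. Subtracting $g\cdot(\theta+\eta u)$ from the first equation turns it into $\Phi-\eta$. Adding $u(\Phi-\eta)$ to the other equations turns them into $\theta+u\Phi$. Now $\Phi-\eta$ can be used as a variable in place of $\eta$, and $\eta$ occurs nowhere else. Therefore
\[
[Z^\circ,h]\sim\big(P[u];\ \theta+u\Phi\big)\sim[X,\theta].\qedhere
\]
\end{proof}

\section{Negligible pairs}\label{sec:pairs}

\begin{defn}
A \emph{pair} $(Z,h)$ is a quasi-affine scheme with a regular function. We often omit $h$. Subschemes carry the restricted function, and
\[
(Z,h)\times(Z',h')=(Z\times Z',\ h+h').
\]
Unless a function is specified, $\BA^k$ carries the zero function. We put
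\[
\Omega=(\Gm,x),\qquad \Omega_d=(\BA^d\setminus\{0\},x_1).
\]
\end{defn}

To pass to affine schemes we use Jouanolou's device \cite{Jou}. For a list $g\in\CO(Z)^m$ without common zeros, let
\[
Z\langle g\rangle=\{g\cdot u=1\}\subseteq Z\times\BA^m,
\]
with the function pulled back from $Z$. If $Z$ is the complement of $\{g=0\}$ in an affine scheme, then $Z\langle g\rangle$ is affine. We call $(Z,h)$ \emph{straight} if $[Z\langle g\rangle,h]\approx(\BC;\emptyset)$ for a list $g$ such that $Z\langle g\rangle$ is affine.

\begin{lem}\label{lem:straight}
This condition does not depend on $g$. If $Z'\subseteq Z$ is a straight closed subscheme, then $Z$ is straight if and only if $Z\setminus Z'$ is straight.
\end{lem}

\begin{proof}
If $Z$ is affine, then $g\cdot u_0=1$ for some $u_0\in\CO(Z)^m$, and $(u,t)\mapsto u+tu_0$ is an isomorphism $Z\langle g\rangle\times\BA^1\to Z\times\BA^m$ over $Z$. So in this case $[Z\langle g\rangle,h]\approx[Z,h]$.

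In general, let $Z\langle g\rangle$ be affine and let $g'$ be any list without common zeros. Then $Z\langle g'\rangle\langle g\rangle=Z\langle g\rangle\langle g'\rangle$ is affine, and its system is $\approx[Z\langle g\rangle,h]$. By symmetry this proves the first claim. It also shows that $Z\langle g'\rangle$ is straight if and only if $Z$ is. For the second claim we may therefore pull everything back to an affine $Z\langle g\rangle$, where Lemma~\ref{lem:excision} applies.
\end{proof}

\begin{defn}
A pair $Z$ is \emph{null} if $Z\times S$ is straight for every pair $S$. It is \emph{negligible} if $Z\times\Omega^n$ is null for some $n\ge0$. It is \emph{linear} (in the variables $v$) if it has the form
\[
(S\times\BA^m,\ g_0+g_1v_1+\dots+g_mv_m),
\]
where $m\ge1$, all $g_i$ belong to $\CO(S)$, and $g_1,\dots,g_m$ have no common zero.
\end{defn}

\begin{prop}\label{prop:rules}
Let $Z$ be a pair and $Z'$ a closed subscheme.
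\begin{enumerate}
\item[(a)] If $Z$ is null or negligible, then so is its product with any pair. The pair $Z\times\BA^1$ is null if and only if $Z$ is null.
\item[(b)] If $Z'$ is null, then $Z$ is null if and only if $Z\setminus Z'$ is null.
\item[(c)] Linear pairs are null.
\item[(d)] If two of $Z$, $Z'$ and $Z\setminus Z'$ are negligible, then so is the third.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from the definition and Lemma~\ref{lem:independent}. Part (b) follows from Lemma~\ref{lem:straight}.

For an affine pair $(S,h)$, the system of $(\BA^1,x)\times S$ consists of the polynomial $x+h-\xi\cdot f$, which is a variable. Passing to $S\langle g\rangle$ for a general $S$, we see that $(\BA^1,x)$ is null. In a linear pair, the open part $\{g_1\ne0\}$ is a product with the factor $(\BA^1,x)$, so it is null. If $m=1$, this is the whole pair. Otherwise the closed part $\{g_1=0\}$ is linear in $v_2,\dots,v_m$, and (c) follows from (b) by induction.

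For (d), we multiply by a power of $\Omega$ and assume that the two given pairs are null. By (b), the only case to consider is that $Z$ and $Z\setminus Z'$ are null. Let $\mathcal I$ be the ideal of $Z'$, and let $C\subseteq Z\times(\BA^1,x)$ be defined by the ideal $x\mathcal I$. The closed subscheme $Z'\times(\BA^1,x)$ of $C$ is null, and its complement is $Z\setminus Z'$. Hence $C$ is null. The closed subscheme $\{x=0\}$ of $C$ is the null pair $Z$, and its complement is $Z'\times\Omega$. Hence $Z'\times\Omega$ is null.
\end{proof}

We write $Z_1\simeq Z_2$ if, for every pair $S$, the product $Z_1\times S$ is negligible exactly when $Z_2\times S$ is. This equivalence relation is compatible with products.

A \emph{stratification} of a variety is a finite increasing chain of closed subsets, from the empty set to the whole variety. The successive differences are its \emph{strata}. A product of stratified varieties is stratified by the products of the strata, in lexicographic order. For example, $\Omega_d$ is stratified by the punctured first axis, which is $\Omega$, and its complement, which is linear in $x_1$. Proposition~\ref{prop:rules} now gives the following.

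\begin{cor}\label{cor:rules}
\begin{enumerate}
\item[(a)] If one of $Z$, $Z'$ and $Z\setminus Z'$ is negligible, then the other two are related by $\simeq$.
\item[(b)] If all strata of $Z$ are null, then $Z$ is null. If all strata except one, say $D$, are null, then $Z\simeq D$.
\item[(c)] We have $Z\simeq Z\times\BA^1\simeq Z\times\Omega\simeq Z\times\Omega_d$.
\end{enumerate}
\end{cor}

\section{The reduction theorem}\label{sec:reduction}

In this section $G$ is a non-abelian reductive group. We fix an irreducible $G$-module $V$ of dimension $d\ge2$.

Let $B$ be the coordinate ring of an affine $G$-scheme. Write $B=B^G\oplus B_+$, where $B_+$ is the sum of the non-trivial isotypic components. Since $B^GB_+\subseteq B_+$, the ideal generated by $B_+$ is
\[
J(B)=B_++B_+B_+ .
\]
Its zero set is the fixed locus, and $B^G$ maps onto $B/J(B)$. The formula shows that $J(B)$ lies in the subalgebra generated by $B_+$. This has the following consequence.

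\begin{lem}\label{lem:generators}
Let $b_1,\dots,b_k\in B^G$ generate the algebra $B/J(B)$. Then there is a $G$-module $U$ with $U^G=0$ and an equivariant morphism $y\colon\Spec B\to U$ whose components generate the ideal $J(B)$ and, together with the $b_i$, the algebra $B$. The dimension of $U$ can be taken arbitrarily large.
\end{lem}

\begin{proof}
Take for $U$ the dual of a sufficiently large finite-dimensional submodule of $B_+$. To increase the dimension, add copies of $V$ with zero components.
\end{proof}

First we pass from a negligible pair to a null one.

\begin{lem}\label{lem:null}
Under the hypothesis of Theorem~\ref{thm:reduction}, we can choose $(Z,h)$ with the following further properties, where $o$ is the fixed point.
\begin{enumerate}
\item[(a)] The pair $(Z,h)$ is null, and $h(o)=0$.
\item[(b)] There is a closed curve $\ell\subseteq Z$ through $o$ such that $h\colon\ell\to\BA^1$ is an isomorphism, and some element of $\CO(Z)_+$ agrees with $h$ on $\ell$.
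\end{enumerate}
\end{lem}

\begin{proof}
Adding a constant to $h$ amounts to multiplication by a one-point pair, so we may assume that $h$ vanishes at the fixed point. Let $N\subseteq\End V$ be the variety of endomorphisms of rank at most one, with the function $\tr$ and the conjugation action. By Schur's lemma, $0$ is its only fixed point.

Choose a basis $e_1,\dots,e_d$ of $V$, and let $N^j\subseteq N$ consist of the maps with image in the span of $e_1,\dots,e_j$. Then $N^1=e_1\otimes V^*$ is linear. For $j\ge2$, an element of $N^j\setminus N^{j-1}$ is uniquely of the form $v\otimes\varphi$, where $v=e_j+\sum_{i<j}c_ie_i$ and $\varphi\ne0$. Using $\varphi(v)$ as a coordinate in place of $\varphi(e_j)$, we identify this stratum with $\BA^{j-1}\times\Omega_d$. So $N$ has a stratification in which every stratum is null or has a factor $\Omega$.

Choose $n\ge1$ such that $Z\times\Omega^n$ is null, and multiply $Z$ by $n$ copies of $N$. Every stratum of the product has a null factor, so the product is null. It has exactly one fixed point. Let $\ell$ be the line spanned by the matrix unit $E_{11}$ in the first copy of $N$, with the other coordinates at their fixed points. The function $A\mapsto\tr\big(A(E_{11}-E_{22})\big)$ agrees with $\tr$ on this line. It lies in $\CO(N)_+$, since no non-zero traceless matrix is invariant.
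\end{proof}

From now on $Z$ is as in Lemma~\ref{lem:null}, and $J=J(\CO(Z))$. The algebra $\CO(Z)/J$ is local and finite-dimensional, and $h$ is nilpotent in it. We shall need to shrink this algebra. The next lemma allows us to do so.

\begin{lem}\label{lem:pinch}
Let $(S,h_S)$ be a pair, where $S$ is an affine variety with trivial $G$-action, and put $J_S=J\otimes\CO(S)$. Let $B\subseteq\CO(Z\times S)$ be a subalgebra which contains $J_S$ and $h+h_S$, and restricts onto $\CO(\{o\}\times S)$. Then $B$ is $G$-stable and finitely generated, $J(B)=J_S$, and $(\Spec B,h+h_S)$ is straight.
\end{lem}

\begin{proof}
The group acts trivially modulo $J_S$. Hence $B$ is stable, $B_+=\CO(Z\times S)_+$, and $J(B)=J_S$. The kernel of $\CO(Z\times S)/J_S\to\CO(S)$ is nilpotent, and the successive quotients of its powers are finite $\CO(S)$-modules, hence finite $B$-modules. As $J_S\subseteq B$, the ring $\CO(Z\times S)$ is a finite $B$-module. By the Artin--Tate lemma, $B$ is finitely generated.

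The morphism $Z\times S\to\Spec B$ is finite and surjective. It is an isomorphism outside the zero set of the common ideal $J_S$, that is, outside $\{o\}\times S$ and its image. By Lemma~\ref{lem:null}(b), the restriction of $J_S$ to $\ell\times S$ is the whole ideal of $\{o\}\times S$. So $B$ restricts onto $\CO(\ell\times S)$. Thus $\ell\times S$ is a closed subscheme of $\Spec B$, with complement $(Z\setminus\ell)\times S$. Both $\ell$ and $Z\setminus\ell$ are null by Proposition~\ref{prop:rules}, and Lemma~\ref{lem:straight} completes the proof.
\end{proof}

\begin{lem}\label{lem:hypersurface}
Let $G$ act on a stable affine space $X$. Let $f\colon X\to W$ be an equivariant morphism to a $G$-module, with zero scheme $Y$, and let $F\in\CO(X)^G$. Suppose that $(Y,F)$ is straight. Then, for every $G$-module $U$ of sufficiently large dimension, the $G$-scheme
\[
\big\{(x,\xi,y,\eta)\in X\times W^*\times U\times U^*\ :\ F(x)=\xi(f(x))+\eta(y)\big\}
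\]
is a stable affine space.
\end{lem}

\begin{proof}
Choose $k$ such that $\CO(X\times\BA^k)$ is a polynomial algebra. Over this algebra, the displayed equation is the $(\dim U)$-fold suspension of $[Y\times\BA^k,F]$. So it is a trivial system when $\dim U$ is large.
\end{proof}

Note that every closed $G$-stable subscheme of $X$ is the zero scheme of such an $f$.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
\emph{Step 1.} Apply Lemma~\ref{lem:pinch} to a one-point pair with function $-1$ and the algebra $B_1=\BC[h]+J$. We obtain a straight pair $(Y_1,h-1)$, where $Y_1=\Spec B_1$. By Lemma~\ref{lem:generators}, we can embed $Y_1$ equivariantly as a closed subscheme of $\BC\times U_1$, where $U_1^G=0$ and the first coordinate $t$ restricts to $h$. The only fixed point of $Y_1$ is the origin. Let $f\colon\BC\times U_1\to W$ be equivariant with zero scheme $Y_1$. For every sufficiently large module $U$ with $U^G=0$, Lemma~\ref{lem:hypersurface} gives a stable affine space
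\[
X_1=\big\{(t,v,\xi,y,\eta)\ :\ t-1=\xi(f(t,v))+\eta(y)\big\}.
\]
We shall choose $U$ in Step 2. The fixed locus of $X_1$ does not depend on this choice. It is
\[
S=\big\{(t,\xi)\in\BC\times(W^*)^G\ :\ t-1=\xi(f(t,0))\big\}.
\]
The map $f(t,0)$ has values in $W^G$ and vanishes exactly at $t=0$. Its components therefore generate an ideal $(t^m)$ with $m\ge1$. After an invertible $\BC[t]$-linear change of $\xi$, the equation of $S$ becomes $t-1=\xi_1t^m$. Hence
\[
\CO(S)=\BC[t^{\pm1},s_1,\dots,s_j]
\]
for some $j\ge0$.

\emph{Step 2.} In $\CO(Z\times S)/J_S$ the element $t-h$ is invertible, since $h$ is nilpotent. Let $B_2\subseteq\CO(Z\times S)$ be the preimage of the subalgebra $\BC[(t-h)^{\pm1},s_1,\dots,s_j]$. Restriction to $\{o\}\times S$ is an isomorphism $B_2/J_S\to\CO(S)$. Put $Y_2=\Spec B_2$. By Lemma~\ref{lem:pinch}, the pair $(Y_2,h-t)$ is straight, and the fixed locus of $Y_2$ is $S$. On this locus the function $h-t$ has no zero.

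We now embed $Y_2$ in $X_1$. Lift the coordinates $(t,\xi)$ of $S$ to an invariant morphism $(\tilde t,\tilde\xi)\colon Y_2\to\BC\times(W^*)^G$. Apply Lemma~\ref{lem:generators} to its components. We get a morphism $\tilde y\colon Y_2\to U$, where $U^G=0$ and $U$ is large enough for Step 1. The invariant function
\[
\delta=\tilde t-1-\tilde\xi\big(f(\tilde t,0)\big)
\]
lies in $J(B_2)$, which is the image of the $G$-linear map $B_2\otimes U^*\to B_2$, $\eta\mapsto\eta(\tilde y)$. Since $G$ is reductive, $\delta=\tilde\eta(\tilde y)$ for an equivariant morphism $\tilde\eta\colon Y_2\to U^*$. Then
\[
(\tilde t,0,\tilde\xi,\tilde y,\tilde\eta)\colon Y_2\to X_1
\]
is an equivariant closed embedding. It maps the fixed locus $S$ of $Y_2$ onto the fixed locus of $X_1$.

\emph{Step 3.} Extend $h-t$ from $Y_2$ to an invariant function $F$ on $X_1$, and let $f'\colon X_1\to W'$ be equivariant with zero scheme $Y_2$. For a large module $U'$ without non-zero invariants, Lemma~\ref{lem:hypersurface} gives a stable affine space
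\[
X_2=\big\{(x,\xi',y',\eta')\ :\ F(x)=\xi'(f'(x))+\eta'(y')\big\}.
\]
At a fixed point of $X_2$ we would have $y'=0$ and $x\in S\subseteq Y_2$. Then $f'(x)=0$, so $F(x)=0$. But $F$ has no zero on $S$. Hence $X_2$ has no fixed point, and neither does the affine space $X_2\times\BA^k$, with $G$ acting trivially on the second factor.
\end{proof}

\section{Moore pairs}\label{sec:moore}

Recall that $M_d=(\Gm\times\BA^1,\lambda w^d)$, where $\lambda$ is the coordinate on $\Gm$. The goal of this section is the following.

\begin{prop}\label{prop:moore}
The pair $M_2\times M_3$ is negligible.
\end{prop}

The coprimality of $2$ and $3$ enters through the curve $\Gamma=\{z^2=w^3\}$, whose normalization $t\mapsto(w,z)=(t^2,t^3)$ is bijective.

\begin{lem}\label{lem:cusp}
Let $S$ be a quasi-affine variety, let $h\in\CO(\Gamma\times S)$, and let $\tilde h$ be the pull-back of $h$ to $\BA^1\times S$. Then $(\Gamma\times S,h)\simeq(\BA^1\times S,\tilde h)$.
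\end{lem}

\begin{proof}
Let $C\subseteq\BA^4$ be the image of the finite morphism $(t,x)\mapsto(t^2,t^3,x,xt)$, and consider the pair $(C\times S,h+x)$. The part $\{w=0\}$ of $C$ is a line with coordinate $x$, and the part $\{w\ne0\}$ is $\Gm\times\BA^1$ with coordinates $t,x$. So our pair has two strata which are linear in $x$, and it is null. Its closed subset $\{x=0\}$ is $(\Gamma\times S,h)$, and the complement is $(\BA^1\times S,\tilde h)\times\Omega$. Apply Corollary~\ref{cor:rules}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moore}]
Write the function of $M_2\times M_3$ as $\mu z_0^2+\lambda w_0^3$. The invertible substitution
\[
\mu=\nu\kappa^{-2},\quad \lambda=\nu\kappa^{-3},\quad z_0=\kappa z,\quad w_0=-\kappa w
\]
identifies this pair with $(\Gm,0)\times K$, where
\[
K=\big(\Gm\times\BA^2,\ \nu(z^2-w^3)\big).
\]
It is enough to prove that $K$ is negligible.

We need an identity in $\BC[w,y]$. Put
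\[
m=-\frac{w+2}{3},\qquad k=m(w-1)=1-\frac{w^2+w+1}{3},
\]
and $\gamma(w,y)=k+(1-k)y$. Then
\begin{equation}\label{eq:matrix}
\begin{pmatrix}1+k(y-1)&-k(w-1)\\ m(y-1)^2&1-k(y-1)\end{pmatrix}
\begin{pmatrix}w-1\\ y\end{pmatrix}
=\begin{pmatrix}(w^3-1)/3\\ \gamma(w,y)\end{pmatrix},
\end{equation}
and the matrix has determinant one.

Let $E$ be the variety $\BA^3\times(\BA^3\setminus\{0\})$, with coordinates $(w,z,y)$ and $(\nu_1,\nu_2,\nu_3)$, and with the function
\[
\nu_1(z^2-w^3)+\nu_2(z-1)+\nu_3\gamma(w,y).
\]
We have $z^2-w^3=(z+1)(z-1)-(w^3-1)$. Together with \eqref{eq:matrix}, this shows that the column $(z^2-w^3,z-1,\gamma)$ is an invertible matrix times the column $(w-1,z-1,y)$. After the corresponding change of $\nu$, the pair $E$ is linear in $(w,z,y)$. So $E$ is null.

The closed subset $\{\nu_2=\nu_3=0\}$ of $E$ is $K\times\BA^1$. Hence it suffices to show that its complement $E'$ is negligible. The open part $\{z^2\ne w^3\}$ of $E'$ is linear in $\nu_1$. On the remaining closed part, $\nu_1$ is a free coordinate which does not occur in the function. By Corollary~\ref{cor:rules} and Lemma~\ref{lem:cusp},
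\[
E'\simeq\big(\BA^2\times(\BA^2\setminus\{0\}),\ \nu_2(t^3-1)+\nu_3\gamma(t^2,y)\big).
\]
Modulo $t^3-1$ we have $t^4+t^2+1\equiv t^2+t+1$, so $\gamma(t^2,y)\equiv\gamma(t,y)$. By \eqref{eq:matrix} again, the column $(t^3-1,\gamma(t^2,y))$ is an invertible matrix times $(t-1,y)$. After a change of $(\nu_2,\nu_3)$, the last pair is linear in $(t,y)$, hence null.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Let $G=\PGL_2(\BC)$, and let $V_d$ be the $\SL_2$-module of forms of degree $d$ in $X$ and $Y$. For even $d$ it is an irreducible $G$-module.

\subsection{The Veronese cone}

Let $Z_2=\{v\otimes v: v\in V_2\}\cong V_2/\{\pm1\}$, with the discriminant of $v$ as its function. In suitable linear coordinates on $V_2$ this function is $v_0v_2+v_1^2$. Since $V_2$ has no invariant line, the origin is the only fixed point of $Z_2$.

\begin{lem}\label{lem:Z2}
$Z_2\simeq M_2$.
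\end{lem}

\begin{proof}
The stratum $\{v_0=v_2=0\}$ is a line with coordinate $v_1^2$, so it is linear. The stratum $\{v_0=0,\ v_2\ne0\}$ has coordinates $\lambda=v_2^2$ and $w=v_1/v_2$, and it is $M_2$. The stratum $\{v_0\ne0\}$ has coordinates $v_0^2$, $v_0v_1$ and $v_0v_2$, and it is linear in the last one.
\end{proof}

\subsection{The octahedral cone}

Consider the projective $G$-variety
\[
I=\big\{([q],[r])\in\BP(V_2)\times\BP(V_4)\ :\ q(\partial_Y,-\partial_X)\,r=0\big\}.
\]
To a point of $I$ we attach the sextic $p=qr$. These sextics form the closure of the orbit of the octahedral form $XY(X^4-Y^4)$. This closure is the quintic del Pezzo threefold, and $I$ is its family of lines; see Mukai and Umemura \cite{MU} and Furushima and Nakayama \cite{FN}. We shall use only the following direct computation.

Set $Y=1$, and represent points of the projective spaces by monic polynomials in $X$. For each $q$, the solutions $r$ form a two-dimensional space. Sorting by the degrees of $q$ and $r$ divides $I$ into six affine spaces. In the table $T=X+s$, and the parameters which occur in a row are the coordinates of that cell.
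\[
\begin{array}{c|c|c|c}
j&q&r&p=qr\\ \hline
0&1&1&1\\
1&1&T&T\\
2&T&1&T\\
3&T&T^4+b&T^5+bT\\
4&T^2-c&T^3+cT&T^5-c^2T\\
5&T^2-c&T^4+6cT^2+c^2+6t(T^3+cT)&\text{see \eqref{eq:sextic}}
\end{array}
\]
To check the table, use translation invariance to assume $s=0$. The three operators are then $\partial_X^2$, $-\partial_X\partial_Y$ and $\partial_Y^2-c\,\partial_X^2$. The cells are listed in lexicographic order of $(\deg q,\deg r)$, so the union $I^j$ of the cells $0,\dots,j$ is closed.

On the last cell we use the coordinates $(\sigma,a,t)$, where $\sigma=s+t$ and $a=c-3t^2$, and we put
\[
u=t^3+at,\qquad L=X+\sigma=T+t.
\]
Expanding the product gives
\begin{equation}\label{eq:sextic}
\begin{split}
p&=T^6+6tT^5+5cT^4-5c^2T^2-6tc^2T-c^3\\
&=L^6+5aL^4-20uL^3-5a^2L^2+4auL-a^3-8u^2.
\end{split}
\end{equation}
Thus $p$ depends only on $(\sigma,a,u)$, and these three quantities are polynomials in the coefficients of $p$. The map $(\sigma,a,t)\mapsto(\sigma,a,u)$ is finite of degree three.

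Define $Z_3\subseteq\End V_6\oplus\End V_2$ as the set of all points
\[
(A,B)=(p\otimes\varphi,\ q\otimes\psi),\qquad ([q],[r])\in I,\ \ \varphi\in V_6^*,\ \ \psi\in V_2^*,
\]
with the invariant function $\tr A+\tr B=\varphi(p)+\psi(q)$. This set is $G$-stable, and it is closed because $I$ is projective. Both $A$ and $B$ have rank at most one, so by Schur's lemma the origin is the only fixed point.

\begin{lem}\label{lem:Z3}
$Z_3\simeq M_3$.
\end{lem}

\begin{proof}
Let $Z^j\subseteq Z_3$ be the closed subset obtained by using only the points of $I^j$. Then $Z^0\cong V_6^*\oplus V_2^*$ is linear. Put $D_j=Z^j\setminus Z^{j-1}$.

For $j=1,3,5$, every $q$ of the cell $j$ occurs in an earlier cell, and no $p$ does. Hence $D_j$ consists of the points which come from the cell $j$ and have $\varphi\ne0$. For $j=2,4$, every $p$ of the cell $j$ occurs in an earlier cell, and no $q$ does. Hence $D_j$ consists of the points which come from the cell $j$ and have $\psi\ne0$.

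For $j=1,3,5$, the monic polynomial $p$ and the functional $\varphi$ are regular functions of $A$ on $D_j$. If $j=1$ or $3$, the coordinates of the cell are polynomials in the coefficients of $p$. They determine $q$, and $\psi$ is the row of $B$ which corresponds to the leading coefficient of $q$. So $D_j$ is the product of the cell with $(V_6^*\setminus\{0\})\times V_2^*$, and it is linear in $\psi$. For $j=2,4$, the coordinates of the cell are polynomials in the coefficients of $q$, and the same argument shows that $D_j$ is linear in $\varphi$. By Corollary~\ref{cor:rules}, we have $Z_3\simeq D_5$.

Let $W\subseteq\BA^3\times\End V_2$ be the image of the finite morphism
\[
(\sigma,a,t,\psi)\mapsto(\sigma,a,u,B)=(\sigma,\ a,\ t^3+at,\ q\otimes\psi),
\]
with the function $\tr B$. By \eqref{eq:sextic}, the variety $D_5$ is $(V_6^*\setminus\{0\})\times W$. Using $\varphi(p)$ as a coordinate in place of $\varphi(X^6)$, we identify the pair $D_5$ with $\Omega_7\times W$. Hence $Z_3\simeq W$.

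Now consider the pair
\[
E=\big(W\times\BA^2,\ \tr B+\lambda u+\mu a\big).
\]
Its open part $\{(u,a)\ne0\}$ is linear in $(\lambda,\mu)$. On the closed part $\{u=a=0\}$ we have $t=0$ and $q=(X+\sigma)^2$, so this part is linear in $\psi$. Thus $E$ is null. Its closed subset $\{\lambda=\mu=0\}$ is $W$, and therefore $W\simeq E'$, where $E'=\{(\lambda,\mu)\ne0\}$.

The closed part $\{B=0\}$ of $E'$ is $\BA^3\times(\BA^2\setminus\{0\})$, and it is linear in $(u,a)$. On the part $\{B\ne0\}$, the polynomial $q$ is a regular function of $B$, and hence $t=\sigma-s$ is regular as well. This part has the coordinates $\sigma$, $a$, $t$, $\psi\ne0$ and $(\lambda,\mu')\ne0$, where $\mu'=\mu+\lambda t$. Its function is
\[
\psi(q)+\lambda t^3+\mu'a .
\]
Where $\mu'\ne0$, it is linear in $a$. Where $\mu'=0$, we have $\lambda\ne0$, and taking $\psi(q)$ as a coordinate identifies this locus with $\BA^2\times\Omega_3\times M_3$. Corollary~\ref{cor:rules} gives $E'\simeq M_3$.
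\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The affine $G$-variety $Z_2\times Z_3$ has exactly one fixed point, and its function is invariant. By Lemmas~\ref{lem:Z2} and~\ref{lem:Z3}, we have $Z_2\times Z_3\simeq M_2\times M_3$. So this pair is negligible by Proposition~\ref{prop:moore}. Theorem~\ref{thm:reduction} now gives an algebraic action of $G$ on an affine space without fixed points.
\end{proof}

\end{document}
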